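\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cR{{\mathcal R}}\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}\def\fS{{\mathfrak S}}
\def\dd{{\vee\vee}}
\def\md#1{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\slo}{sl}

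\title[Isomorphisms of moduli spaces of sheaves]{On the isomorphisms between moduli spaces of sheaves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the isomorphisms between Gieseker moduli spaces of sheaves of rank at least two on arbitrary smooth projective surfaces, when the second Chern class is large. Using the projective spaces swept out by elementary modifications, we show that they come from isomorphisms of polarized surfaces and from twists by line bundles, up to translations governed by the Albanese variety. This gives a Torelli theorem for the surface and its polarization, and an analogue of the description of automorphism groups obtained by Kouvidakis and Pantev for curves.
\end{abstract}

\maketitle

\section{Introduction}

Apart from a few cases of low genus, a moduli space of vector bundles with fixed determinant on a complex projective curve determines the curve \cite{mn,nr}. Kouvidakis and Pantev \cite{kp} described the isomorphisms between such spaces: they are compositions of isomorphisms of curves, twists by line bundles, and duality. Another proof, based on Hecke curves, was found by Hwang and Ramanan \cite{hr}.

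On surfaces such statements fail, since a K3 surface can be a moduli space of sheaves on a different K3 surface \cite{mukai}. The case of rank one, that is of Hilbert schemes of points, is by now well understood. Belmans, Oberdieck and Rennemo \cite{bor} treated weak Fano surfaces and surfaces of general type. The surfaces with unnatural automorphisms preserving the big diagonal were classified in \cite{bsv}, and Sarkar \cite{sarkar} recently proved that a surface which is not K3 can be recovered from its Hilbert schemes. In higher rank a lot is known about the moduli spaces when $c_2$ is large \cite{gl,og,li-pic,ch}. But outside the hyperk\"ahler setting, where lattice methods apply, we know of no published description of their isomorphisms. Does the moduli space determine the surface? Does it remember the polarization? What are its automorphisms? In this paper we answer these questions for all surfaces and all ranks, when $c_2$ is large.

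Let $X$ be a smooth connected complex projective surface, $H$ an ample divisor, $L$ a line bundle and $r\ge 2$. We denote by $M_c=M_c(X,H,r,L)$ the moduli space of Gieseker semistable sheaves of rank $r$, determinant $L$ and second Chern class $c$. It comes with an Abel--Jacobi map $a:M_c\to\Alb(X)$, whose definition is recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{main}
Fix $(X,H,r,L)$ and $(X',H',r',L')$, with $r,r'\ge 2$. There is a constant $c_*$ such that for any $c\ge c_*$, any $c'$, and any isomorphism
$$f:M_c(X,H,r,L)\longrightarrow M_{c'}(X',H',r',L'),$$
the following holds.
\begin{enumerate}
\item We have $r=r'$. There is an algebraic family of isomorphisms $g_s:X\to X'$, parametrized by $s\in\Alb(X)$, such that $g_s^*H'$ is numerically proportional to $H$.
\item For every slope-stable $E\in M_c$, there is a line bundle $N$ on $X'$ such that
$$f(E)\simeq (g_{a(E)})_*E\otimes N.$$
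\end{enumerate}
If $\Aut^0(X)$ is a linear algebraic group, then $g_{a(E)}$ and $N$ can be taken independent of $E$.
\end{theorem}

Slope-stable sheaves are dense, so this determines $f$. The last hypothesis holds for instance when $X$ has nonzero topological Euler characteristic, and we will see on an abelian surface that it cannot be dropped. In contrast with curves, duality does not appear. On $\PP^2$, for example, the moduli spaces with determinants $\cO(d)$ and $\cO(-d)$ are birational, but for large $c$ they are not isomorphic unless $r$ divides $2d$.

Our main tool is the family of projective spaces $\PP^{r-1}\subset M_c$ parametrizing the elementary modifications of a given bundle at a given point. These are contracted by the morphism to the Uhlenbeck space. The main difficulty is that nothing singles them out a priori: on a K3 surface, for example, the canonical class of $M_c$ is of no help. We will show that a nef divisor which does not contract them has to be very large, and that this cannot happen for both $f$ and $f^{-1}$.

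\medskip
When twisting by the relevant line bundles preserves Gieseker semistability, we get the full automorphism group.

\begin{theorem}\label{aut}
Suppose that $\Aut^0(X)$ is linear, and either that $r$ and $L\cdot H$ are coprime, or that $L$ is numerically a rational multiple of $H$ (possibly zero). For $c\gg0$ there is an exact sequence
$$1\to\Pic(X)[r]\to\Aut(M_c)\to G\to 1,$$
where $G$ is the group of those $g\in\Aut(X)$ such that $g^*H\equiv H$ and $g^*L\otimes L^{-1}$ is an $r$-th power. In particular, on $\PP^2$ we have $\Aut(M_c)=\PGL_3$ for every rank and determinant, as soon as $c$ is large enough.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Our general reference is \cite{hl}. Constants, and the meaning of $c\gg0$, depend only on the data fixed in Theorem \ref{main}. Cohomology and the spaces $N^1$ have rational coefficients. A \emph{curve} in $M_c$ is complete and irreducible. If it lies in the stable locus, we freely replace it by a smooth finite cover carrying a family of sheaves. We write $K=K_X$, we denote slopes by $\slo$, and a subscript $0$ on $\Hom$ or $\Ext$ means traceless. A sheaf $E$ is \emph{unobstructed} if $\Hom(E,E\otimes K)_0=0$.

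\subsection{Large second Chern class}
A subset of $M_c$ will be called \emph{thin} if its codimension tends to infinity with $c$. The following is due to Gieseker--Li \cite{gl} and O'Grady \cite{og}; see also \cite[Chapter 9]{hl}.

\begin{theorem}\label{large}
For $c\gg0$, $M_c$ is normal and irreducible, of dimension $2rc-(r-1)L^2-(r^2-1)\chi(\cO_X)$. For a fixed $e\geq 0$ and a fixed line bundle $B$, the following loci are thin:
\begin{enumerate}
\item the sheaves $E$ with a nonzero subsheaf of rank $<r$ and slope $\ge\slo(E)-e$;
\item the sheaves $E$ such that $\Hom(E,E\otimes B)_0\ne0$.
\end{enumerate}
\end{theorem}

For a bundle $F$ of rank $r$, the scheme $\Quot(F,l)$ of subsheaves of colength $l$ is irreducible of dimension $(r+1)l$. Those whose quotient is supported at a given point form an irreducible subvariety of dimension $rl-1$ \cite{el}. Stratify the slope-stable locus by the length of $E^\dd/E$. Since $r+1<2r$, we see that (2) remains true on this locus with $E^\dd$ in place of $E$.

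Let $U_c\subset M_c$ be the set of slope-stable $E$ such that $E^\dd$ is unobstructed. It is open, as one sees by taking reflexive hulls of one-parameter families, and its complement is thin. It is contained in the smooth open set $U_c^+$ of unobstructed slope-stable sheaves. We often drop the index $c$.

\subsection{Elementary modifications}\label{sec:modif}
Let $\cF$ be a family of torsion-free sheaves of rank $r$, parametrized by a smooth variety $B$. We denote by $B\md l$ the variety of tuples $(b;x_i,p_i)_{1\le i\le l}$, where the $x_i$ are distinct points at which $\cF_b$ is locally free, and $p_i$ is a quotient line of the fiber of $\cF_b$ at $x_i$. It carries the family of kernels of $\cF_b\to\bigoplus\CC_{x_i}$. It is a $(\PP^{r-1})^l$-bundle over the complement of a subset of codimension at least two in $B\times X^l$, so that
\begin{equation}\label{kunneth}
H^2(B\md l)=H^2(B\times X^l)\oplus\QQ^l,
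\end{equation}
where $\QQ^l$ is spanned by the relative canonical classes. Local universal families suffice to define $U_{c-l}\md l$ and its morphism to $U_c$. The image of a line in a fiber $\PP^{r-1}$ of $U_{c-1}\md 1$ is called a \emph{Hecke line}.

Let $\partial\subset U$ be the locus of sheaves that are not locally free. Let $\Sigma_l\subset U$ be the locus where $E^\dd/E$ is the structure sheaf of $l$ distinct points $x_i$. Near $x_i$, such a sheaf is $\mathfrak m_{x_i}\oplus\cO^{r-1}$, whose versal deformation is the cokernel of
\begin{equation}\label{versal}
(u-u_0,\,v-v_0,\,t_1,\dots,t_{r-1}):\cO\longrightarrow\cO^{r+1}.
\end{equation}
As $E^\dd$ is unobstructed, $U$ is smooth over the product of these local deformation spaces. Hence $\Sigma_l$ is smooth, and $\partial$ is irreducible of codimension $r-1$, with $\Sigma_1$ dense in it.

Once the points are ordered, the normal bundle of $\Sigma_l$ is a sum $\cN_1\oplus\dots\oplus\cN_l$. The closure of $\Sigma_{l-1}$ has $l$ smooth branches along $\Sigma_l$, with normal directions the $\cN_i$. From $\mathcal Ext^1(E,E)_{x_i}=\mathcal Ext^2(\CC_{x_i},E)$ one gets
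\begin{equation}\label{normal}
\cN_i=T_i^\vee\otimes K_{x_i}^{-1},
\end{equation}
where $T_i$ is the relative tangent bundle of the $i$-th factor $\PP^{r-1}$.

\subsection{Tautological classes}
Determinants of cohomology define $\QQ$-line bundles on the stable locus, with classes $\mu(\alpha)$, for $\alpha\in N^1(X)$, and $\lambda$ \cite[Section 8.1]{hl}. On a curve $T$ with family $\cE$ and projection $p:T\times X\to T$, their degrees are
$$\mu(\alpha)\cdot T=\frac{\Delta(\cE)\cdot\alpha}{2r},\qquad
\lambda\cdot T=-\deg Rp_*\cE+\frac{\chi}{r}\deg\cE|_{T\times\{x\}}.$$
Here $\Delta=2rc_2-(r-1)c_1^2$, the point $x$ is general, and $\chi=\chi(\cE_t)=-c+O(1)$. A Hecke line has $\lambda$-degree one. If $T$ comes from $\Quot(F,l)$, then
\begin{equation}\label{sweep}
\mu(\alpha)\cdot T=\alpha\cdot Z,
\end{equation}
where $Z$ is the one-cycle swept out on $X$ by the quotients. We let $D=\mu(H)$. The next result is due to Le Potier and Li \cite[Theorems 8.2.8 and 8.2.11]{hl}.

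\begin{theorem}\label{uhl}
A multiple of $D$ extends to a globally generated line bundle on $M$, defining a birational morphism $\pi$. The fiber of $\pi$ through a slope-stable sheaf $E$ consists of the sheaves with the same double dual and the same zero-cycle $[E^\dd/E]$.
\end{theorem}

We will use the relative Bogomolov inequality: on a smooth projective surface fibered over a curve, a torsion-free sheaf which is semistable on the general fiber has $\Delta\ge0$ \cite{moriwaki}.

\begin{lemma}\label{dd}
Let $T\subset U$ be a curve whose general member $E$ lies in $\Sigma_l$, with $l\ge0$, and let $Z$ be the cycle swept out by its singular points. If $E^\dd$ is slope-stable for an ample class $\alpha$, then $\mu(\alpha)\cdot T\ge\alpha\cdot Z$. For $\alpha=H$, equality implies that $E^\dd$ does not depend on the general member $E$.
\end{lemma}

\begin{proof}
The reflexive hull $\cF$ of $\cE$ is a family of sheaves of $U_{c-l}$ with general member $E^\dd$, and $c_2(\cE)=c_2(\cF)+[\cF/\cE]$. Apply the Bogomolov inequality on $T\times\Gamma$, where $\Gamma$ is a general curve in a large multiple of $\alpha$. This gives $\Delta(\cF)\cdot\alpha\ge0$. The equality case follows from Theorem \ref{uhl}.
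\end{proof}

Finally let $J=\Alb(X)$, and let $\mathcal P$ be a Poincar\'e bundle on $X\times\Pic^0(X)$. The inverse determinant of the cohomology of $E\otimes\mathcal P$ is a line bundle on $\Pic^0(X)$. After a choice of origin this defines $a:M_c\to J$, and a modification at $x$ adds $\alb(x)$ to $a$.

The general fiber of $a$ is irreducible for $c\gg0$. Indeed, let $\Gamma\subset X$ be a smooth ample curve and $F$ a slope-stable bundle. For $l\geq 2g(\Gamma)$ the maps $\Quot(F|_\Gamma,l)\to\Gamma^{(l)}\to J$ are surjective with connected fibers, and the second one is smooth. This provides a section of the finite part of the Stein factorization of $a$.

\section{General strategy}

From now on we use $f$ to identify the two moduli spaces, and we put a prime on everything that comes from $X'$. Comparing dimensions shows that $c'$ tends to infinity with $c$. So the complement of
$$\Omega=U\cap U'$$
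is thin, uniformly in $f$. This has the following consequence.

\begin{lemma}\label{avoid}
Fix $l$. For $c\gg0$ and $F\in U_{c-l}$ general, all the subsheaves of $F$ of colength $l$ belong to $\Omega$.
\end{lemma}

\begin{proof}
Otherwise $M\setminus\Omega$ would have dimension at least $\dim M_{c-l}=\dim M-2rl$.
\end{proof}

We want to show that $\pi$ and $\pi'$ have the same fibers on $\Omega$. For this we express $D'$ in terms of the tautological classes of $X$ (Section \ref{sec:pic}), and we prove that the coefficient of $\lambda$ vanishes (Section \ref{sec:nef}). Then $f$ induces a birational map between the parameter spaces $M_{c-1}\times X$ and $M'_{c'-1}\times X'$ of our projective spaces. From this map we extract the isomorphisms $g_s$, and we obtain the expected formula for $f$ along some $\Sigma_l$ (Section \ref{sec:surface}). A vanishing statement for the conormal bundle then extends the formula to the whole slope-stable locus (Section \ref{sec:proof}).

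\section{Line bundles on the moduli space}\label{sec:pic}

\begin{prop}\label{pic}
For $c\gg0$, the first Chern class of any line bundle on $U_c^+$ is of the form $\mu(A)+h\lambda+a^*\theta$, with $A\in N^1(X)$, $h\in\QQ$ and $\theta\in N^1(J)$.
\end{prop}

The same then holds on any open subset whose complement has codimension at least two, and it is enough to work on $U_c$. In rank two this is a theorem of Li \cite{li-betti,li-pic}. We follow his plan, which is to restrict to the boundary and then to stabilize. For the first step we use O'Grady's modifications along curves \cite{og}. For the second one we replace the appeal to Taubes' stability theorem by a degeneration.

\subsection{Restriction to the boundary}

\begin{lemma}\label{lefschetz}
Let $\rho:Z\to V$ be a birational morphism of projective varieties of dimension $n$, and $P$ the pull-back of an ample class. Let $\Lambda\subset Z$ be the common zero locus of at most $n-2$ sections of line bundles that are numerically positive multiples of $P$. If a line bundle $\cL$ is numerically trivial on $\Lambda$ and on the fibers of $\rho$, then it is numerically trivial.
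\end{lemma}

\begin{proof}
We may suppose that $Z$ is smooth and $V$ is normal. The class $P^{n-2}$ is represented by a cycle on $\Lambda$, so $\cL\cdot P^{n-1}=\cL^2\cdot P^{n-2}=0$. By the Hodge index theorem, $\cL$ is numerically trivial on the preimage $S$ of a general complete intersection surface in $V$. By Kawamata--Viehweg vanishing, $\Pic^0(Z)$ maps onto $\Pic^0(S)$. After taking a power and twisting, we may thus suppose that $\cL|_S$ is trivial.

The class group of a normal projective variety injects into that of a general complete intersection surface \cite{rs}. Hence $\cL$ is defined by a $\rho$-exceptional divisor, which is zero by the negativity lemma.
\end{proof}

\begin{lemma}\label{boundary}
For $c\gg0$, a line bundle $\cL$ on $U$ which has degree zero on all the curves in $\partial$ has $c_1(\cL)=0$.
\end{lemma}

\begin{proof}
Fix a smooth curve $\Gamma$ of genus $\gamma\ge2$ in a multiple of $H$, such that $\Gamma^2+1-\gamma>2^r$. Let $U^\sharp\subset U$ be the set of those $E$ whose nonzero subsheaves of lower rank have slope $<\slo(E)-\Gamma\cdot H$, and such that $\Hom(E^\dd,E^\dd(K+2\Gamma))_0=0$. Its complement is thin. Let $\Lambda\subset U$ be the locus where $E|_\Gamma$ is not a semistable bundle. We claim that $\cL$ has degree zero on any curve $T\subset\Lambda\cap U^\sharp$.

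We may suppose that $T\not\subset\partial$. For the general member there is then a sequence of bundles $0\to S\to E|_\Gamma\to Q\to0$ with $\slo(S)>\slo(Q)$. Let $s$ be the rank of $S$. Extend the sequence flatly over $T$, and let $\cE'\subset\cE$ be the family of kernels of the maps $E\to Q$. We get $0\to Q(-\Gamma)\to E'|_\Gamma\to S\to0$ for the general member, and a section of the relative Quot scheme of $\cE'|_{T\times\Gamma}$ over $T$. This section lies in a component $Z$ such that
$$\dim Z\ge1+\chi(Q(-\Gamma),S)\ge 1+(\Gamma^2+1-\gamma)\geq 2^r+2.$$
A point $z\in Z$ over $t$ defines a sheaf $E_z=\ker(E'_t\to S_z)(\Gamma)$, with the same invariants as $E_t$. Since $E_t(-\Gamma)\subset E_z\subset E_t(\Gamma)$ and $E_t\in U^\sharp$, we have $E_z\in U$. So the map $T\to U$ extends to $Z$. Moreover $E_z\in\partial$ whenever $S_z$ has torsion.

Let $\cS$ be the universal quotient on $Z\times\Gamma$. The canonical map $\wedge^s\cE'\to\det\cS$ vanishes exactly where $S_z$ has torsion. Choose very ample $B_T$ and $B_\Gamma$ such that $\wedge^s\cE'|_{T\times\Gamma}\otimes(B_T\boxtimes B_\Gamma)$ is generated by global sections, say by $n$ of them. Choose also $x\in\Gamma$ such that $\cE'$ is locally free along $T\times\{x\}$. Each $z$ gives $n$ sections of $\det S_z\otimes B_\Gamma$, up to a common scalar. This is a morphism $\rho:Z\to T\times\PP$, where $\PP$ is the bundle of lines in $\cW^{\oplus n}$, and $\cW$ is the direct image on $\Pic^d(\Gamma)$ of the Poincar\'e bundle normalized at $x$, with $d\gg0$.

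The bundle $\cW^\vee$ is ample \cite[VII.2.2]{acgh}. So $P=\det\cS|_{Z\times\{x\}}\otimes B_T^2$ is the pull-back by $\rho$ of an ample line bundle. A locally free quotient is the only point in its fiber, hence $\rho$ is birational onto its image and the curves it contracts are mapped to $\partial$. Finally, $\wedge^s\cE'|_{T\times\{x\}}\otimes B_T^2$ is generated by $2^r$ sections. They give sections of $P$ whose common zeros are mapped to $\partial$. Our claim now follows from Lemma \ref{lefschetz}.

The locus $\Lambda$ is the base locus of the generalized theta functions of $\Gamma$ \cite{faltings}, which are sections of a line bundle numerically proportional to $D$. Outside $\Lambda$, the map they define factors through a moduli space of bundles on $\Gamma$. So $k=(r^2-1)(\gamma-1)+1$ linear combinations of them suffice to cut out $\Lambda$. For $c\gg0$, a general linear section of $M$ of dimension $k+2$ lies in $U^\sharp$. By Lemma \ref{lefschetz} applied to $\pi$, the bundle $\cL$ is numerically trivial on this section. We conclude by the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{gm}.
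\end{proof}

Fix $c_0$ such that Lemma \ref{boundary} and the first assertion of Theorem \ref{large} hold for $c\ge c_0$, and such that $U_{c_0}$ is nonempty. Fix also a locally free $F_0\in U_{c_0}$.

\begin{coro}\label{inj}
For $c>c_0$, pull-back by $U_{c-1}\md 1\to U_c$ is injective on $H^1$ and on the Chern classes of line bundles.
\end{coro}

\begin{proof}
Let $Y$ be the scheme of all triples $(F,x,p)$, where $F\in U_{c-1}$ is now allowed to be singular at $x$. It is projective and surjective over $\partial$ and over $U_{c-1}\times X$, and the fibers of the latter map are projective spaces. The lines in these fibers form a connected family. Suppose that $c_1(\cL)$ vanishes on $U_{c-1}\md1$. Then it vanishes on every fiber, so by Leray its pull-back to $Y$ comes from $H^2(U_{c-1}\times X)$. By \eqref{kunneth} this pull-back is zero, and Lemma \ref{boundary} applies.

The group $H^1(U_c)$ is pure, since it injects into the $H^1$ of a complete curve. A nonzero kernel would therefore give a nonconstant morphism from $U_c$ to an abelian variety, constant on $U_{c-1}\md1$. The pull-back of an ample bundle would contradict the first part.
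\end{proof}

\subsection{Stabilization}

\begin{lemma}\label{stab}
Let $T\subset U_{c_0}$ be a curve not contained in $\partial$. For $n\gg0$, if the Chern class of a line bundle $\cL$ on $U_{c_0+n}$ vanishes on $\{F_0\}\md n$, then it vanishes on $T\md n$.
\end{lemma}

\begin{proof}
After a base change and a twist, the family $\cF$ on $T\times X$ has determinant $L$. Let $R$ be a sufficiently negative line bundle on $T\times X$. A general map $R^{\oplus(r-1)}\to\cF$ drops rank along a scheme which is finite over $T$. Indeed, by a dimension count, no fiber of this scheme meets both of two fixed general ample curves. The cokernel is thus a flat family of twisted ideal sheaves, of some colength $k$. Scaling the extension class, we deform $\cF$ over $T\times\mathbb A^1$ to the pull-back of
$$\cG=R^{\oplus(r-1)}\oplus(\mathcal I\otimes R^{1-r}\otimes L)$$
by a section of $T\times\Hilb^k(X)\to T$, where $\mathcal I$ is the universal ideal. We do the same for the constant family $F_0$, with the same $R$ and hence the same $k$.

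Let $B$ be the base of any of these families. As in \cite{artamkin}, modifications remove obstructions. If a modification of a member $F$ is obstructed, some nonzero $\phi\in\Hom(F,F\otimes K)_0$ preserves all the hyperplanes $\ker p_i$. For a given $\phi$, this is a nontrivial condition on each $(x_i,p_i)$. So the obstructed locus has codimension at least $n-O(1)$ in each fiber of $B\md n\to B$, and we can remove it without changing $H^2$.

The stack of unobstructed torsion-free sheaves of determinant $L$ is smooth. Hence $\cL$ extends to a quasi-compact open substack containing all the unobstructed sheaves that occur in this proof. Each family thus gets a class $\nu\in H^2(B\times X^n)\oplus\QQ^n$, compatible with pull-back and invariant under deformation. Call its component in $H^2(X^n)\oplus\QQ^n$ the \emph{fiber part}. All our families are connected to $F_0$, so their fiber parts vanish.

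Consider the locally free family $\cG_0$ over $T$ obtained by replacing $\mathcal I$ with $\cO$, and the corresponding class $\nu_0$ on $T\md{k+n}$. Over the reduced subschemes, $\cG$ is a modification of $\cG_0$ at $k$ points. The fiber part of $\nu_0$ is $\fS_{k+n}$-invariant and vanishes when $k$ points are fixed, so it is zero. Hence
$$\nu_0=u+w_1+\dots+w_{k+n},\qquad u\in H^2(T),\quad w\in H^1(T)\otimes H^1(X),$$
where $w_i$ is $w$ on the $i$-th factor.

It follows that $\nu(\cG)$ is given by the same expression, up to a multiple of the exceptional divisor of $\Hilb^k(X)$. This multiple is detected by a line in a fiber of the Hilbert--Chow morphism. Such a line is a pencil of colength one subsheaves of a fixed sheaf, at a singular point. As in Corollary \ref{inj}, it deforms to a pencil at a general point, on which $\nu_0$ has degree zero. So the multiple is zero.

Now the constant family has $\nu=0$, and this class is a pull-back of $\nu(\cG)$. Its component in $H^1(T)\otimes H^1(X^n)$ gives $w=0$, and then $u=0$. Thus $\nu(\cG)=0$, and $\nu(\cF)=0$.
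\end{proof}

\begin{proof}[Proof of Proposition \ref{pic}]
Let $n=c-c_0$. Subtracting a multiple of $\lambda$, we may suppose that our $\QQ$-line bundle $\cL$ has degree zero on Hecke lines. Its class on $U_{c-l}\md l$ then comes from a $\QQ$-line bundle on $U_{c-l}\times X^l$, with class $\nu_l$. An $\fS_n$-invariant divisor class on $X^n$ is the sum of a class $A_1+\dots+A_n$ and of a class pulled back by the sum map $X^n\to J$. Subtracting some $\mu(A)+a^*\theta$, we may therefore suppose that $\nu_n$ vanishes on $\{F_0\}\times X^n$.

By the Lefschetz theorem, $H^1(U_{c_0})$ and the Chern classes of line bundles on $U_{c_0}$ are detected by finitely many curves, not contained in $\partial$, on a general surface section. Lemma \ref{stab} and the K\"unneth formula give $\nu_n=0$ for $n\gg0$. By Corollary \ref{inj} and K\"unneth again, $\nu_{l+1}=0$ implies $\nu_l=0$. So $c_1(\cL)=0$.
\end{proof}

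\section{Nef divisors and Hecke lines}\label{sec:nef}

Choose finitely many line bundles $N_i$ such that the classes $\xi_i=L/r-N_i$ satisfy $\xi_i\cdot H>0$, and let
$$\cK=\{\alpha\in N^1(X)\mid \xi_i\cdot\alpha\ge0\ \text{for all } i\}.$$
We can make $\cK$ an arbitrarily narrow conical neighborhood of $H$. We require two properties:
\begin{itemize}
\item $\cK$ is generated by ample classes for which $F_0$ is slope-stable;
\item every integral class in $\cK$ of square $H'^2$ is proportional to $H$.
\end{itemize}
The modifications of $F_0$ show that a general member of $M_c$, for $c\geq c_0$, is slope-stable for the generators of $\cK$. We make similar choices on $X'$.

\subsection{Two kinds of curves}
We will play special curves, on which $\lambda$ is very negative, against general ones, on which it is not. The special ones are pencils of extensions, as in the study of nef cones in \cite{ch}.

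\begin{lemma}\label{pencil}
For $c\gg0$ there are rational curves $T_i\subset U^+_c$ with $\mu(\alpha)\cdot T_i=\xi_i\cdot\alpha$ for all $\alpha$, and $\lambda\cdot T_i=-c/r+O(1)$.
\end{lemma}

\begin{proof}
Write $N=N_i$. Let $G$ be a slope-semistable bundle of rank $r-1$ and determinant $L\otimes N^{-1}$ \cite[Theorem 5.1.3]{hl}. Let $G'\subset G$ be its modification at $k$ general pairs $(x_j,p_j)$, and consider an extension $0\to N\to E\to G'\to0$.

Suppose that $S\subset E$ is saturated, of rank $0<s<r$ and slope $\ge\slo(E)$. Since $\slo(N)<\slo(E)$ and $G$ is semistable, $S$ cannot contain $N$. So it embeds in $G'$, and gives a nonzero map $\sigma:\det S\to\wedge^sG$. The degree of $\det S$ is bounded below, so these maps vary in a bounded family, of dimension $b$ independent of $k$. If the extension does not split near $x_j$, then $E$ and $S$ are locally free there, and $\sigma(x_j)\in\wedge^s\ker p_j$. By generality this holds for at most $b$ indices. Thus an extension which is locally nonsplit at more than $b$ points is slope-stable.

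The map $\Ext^1(G',N)\to\CC^k$ to the local extension groups has corank at most $h^2(G^\vee\otimes N)$. For some fixed large $k$, we therefore get a pencil of slope-stable sheaves
$$0\to\cO(1)\boxtimes N\to\cE\to\cO\boxtimes G'\to0.$$
It has $\mu(\alpha)$-degree $\xi_i\cdot\alpha$. For general $x$ we have $\cE|_{\PP^1\times\{x\}}=\cO(1)\oplus\cO^{r-1}$. As in Lemma \ref{stab}, a fixed number of modifications along general quotients $\cO(1)$ makes every member unobstructed. We then reach the second Chern class $c$ by modifying along quotients $\cO$, which does not change $\deg Rp_*\cE$. So $\lambda$ has degree $\chi/r+O(1)$.
\end{proof}

\begin{lemma}\label{general}
There is a constant $C$ and, for $c\gg0$, a dense open set $U^\circ\subset U\setminus\partial$, such that any curve $T\subset U$ meeting $U^\circ$ satisfies
$$\mu(\alpha)\cdot T\ge0\ \text{ for }\alpha\in\cK,\qquad \lambda\cdot T\ge-C\sqrt c\,(D\cdot T).$$
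\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{dd}. For the second one, fix $k$ such that $F_0$ is stable on a general curve $\Gamma\in|kH|$. Choose $m>0$ of the order of $\sqrt c$ such that $\chi(E(mH))$ is nonnegative and $O(\sqrt c)$. General modifications impose independent conditions on $H^0(F_0(mH))$. So a general $E\in M_c$ has $H^1(E(mH))=0$, and it is stable on $\Gamma$. By stability, $H^2(E(mH))=0$ for every $E\in U$.

Normalize the family on $T$ so that $\det\cE=L$. Riemann--Roch gives
$$-\lambda\cdot T=\deg Rp_*\cE(mH)+m\,D\cdot T\le\deg p_*\cE(mH)+m\,D\cdot T.$$
The bundle $p_*\cE(mH)$ has rank $O(\sqrt c)$. It embeds in a sum of bundles $\cE|_{T\times\{x\}}$, with $x$ general. It is thus enough to bound their maximal slope by a constant times $D\cdot T$.

Take the relative Harder--Narasimhan filtration of $\cE|_{T\times\Gamma}$ over $\Gamma$. Denote its graded pieces by $\cG_1,\dots,\cG_q$, their ranks by $r_j$, and let $\eta_j=c_1(\cG_j)/r_j-c_1(\cE)/r$. Let $a_1>\dots>a_q$ be the degrees of the $\eta_j$ along $T$, so that $a_1$ is the maximal slope and $a_q\le 0$. Let $b_j$ be their degrees along $\Gamma$. We have $\Delta(\cG_j)\ge0$ by Bogomolov, and $\eta_j^2\le2a_jb_j$ by the Hodge index theorem. Stability on $\Gamma$ gives $r_1b_1+\dots+r_jb_j\le-1/r$ for $j<q$. Summing by parts, we obtain
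$$k\,D\cdot T=\sum_j\frac{\Delta(\cG_j)}{2r_j}-\frac12\sum_jr_j\eta_j^2\ \ge\ -\sum_jr_ja_jb_j\ \ge\ \frac{a_1-a_q}{r}\ \ge\ \frac{a_1}r,$$
as required.
\end{proof}

\subsection{Invariance of the Uhlenbeck morphism}

\begin{prop}\label{key}
For $c\gg0$ we have $D'=\mu(A)+a^*\theta$ on $U$, with $A\in\cK$. The symmetric statement holds for $D$ on $U'$.
\end{prop}

\begin{proof}
By Proposition \ref{pic} we can write $D'=\mu(A)+h\lambda+a^*\theta$ on $U^+$. There is a similar expression for $D$ on the other side, with a coefficient $h'$. The number $h$ is the degree of the nef class $D'$ on a general Hecke line, which lies in $\Omega$. So either $h=0$ or $h\ge1/2r'$. From $D'\cdot T_i\ge0$ we get
$$\xi_i\cdot A\ge h\,(c/r-O(1)).$$
Hence $A-\varepsilon hcH\in\cK$ for some constant $\varepsilon>0$.

Let $T$ be a general complete intersection curve in a component of a general fiber of $(a,a'):M\to J\times J'$. It lies in $\Omega$ and meets the open sets of Lemma \ref{general} for both surfaces. In particular $D\cdot T>0$, and
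$$D'\cdot T\ge h\,(\varepsilon c-C\sqrt c)\,D\cdot T.$$
If $h>0$ and $c\gg0$, this gives $D'\cdot T>D\cdot T$. If $h'>0$ we get the opposite inequality. So one of the two coefficients vanishes, say $h'$.

A general Hecke line $\ell'$ for $X'$ then lies in a fiber of $\pi$ inside $U$. The classes $\mu(\alpha)$, and those coming from $J$, vanish on $\ell'$. Applying Proposition \ref{pic} to an ample bundle, we see that $\lambda\cdot\ell'\ne0$. But $0=D'\cdot\ell'=h\,\lambda\cdot\ell'$, so $h=0$ as well.
\end{proof}

\begin{coro}\label{fibers}
The morphisms $\pi$ and $\pi'$ have the same fiber through any point of $\Omega$, and this fiber is contained in $\Omega$. Moreover $r=r'$, and $\Sigma_1$ and $\Sigma'_1$ have a common dense open subset.
\end{coro}

\begin{proof}
A fiber of $\pi$ which meets $U$ is connected and contained in $U$. By Proposition \ref{key} it is contracted by $\pi'$, and symmetrically. The union of the positive dimensional fibers in $\Omega$ is $\partial\cap\Omega=\partial'\cap\Omega$, and its codimension is $r-1=r'-1$.
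\end{proof}

\section{Recovering the polarized surface}\label{sec:surface}

\subsection{The surface}

\begin{prop}\label{surface}
We have $a'=\varphi\circ a$ for some isomorphism $\varphi:J\to J'$. There is a family of isomorphisms $g_s:X\to X'$, for $s\in J$, with the following property. If $E\in\Sigma_l\cap\Omega$ is singular at $x_1,\dots,x_l$, then $f(E)$ belongs to $\Sigma'_l$ and is singular at the points $g_{a(E)}(x_i)$.
\end{prop}

\begin{proof}
The pull-back of an ample class by $a'$ vanishes on rational curves, in particular on Hecke lines and on the $T_i$. The $\xi_i$ span $N^1(X)$, so by Proposition \ref{pic} this class comes from $J$. Hence $a'$ is constant on the general fiber of $a$, and symmetrically. This gives $\varphi$.

Let $W\subset U_{c-1}\times X$ be the set of pairs $(F,x)$ such that $F$ is locally free at $x$ and its modifications at $x$ lie in $\Omega$. Its complement has codimension at least two. For general $(F,x)$, Corollary \ref{fibers} shows that $f$ sends the space $\PP^{r-1}$ of these modifications to the space of modifications of some bundle at a point $y(F,x)\in X'$.

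As for the maps induced on varieties of linear spaces in \cite[Section 3]{bm}, we extend $y$ by Zariski's main theorem. Consider it as a rational map on the $\PP^{r-1}$-bundle over $W$. The closure of its graph is finite over the source, since $y$ has to be a singular point of $f(E)$. So $y$ is a morphism, and it descends to $W$.

We claim that $y(F,x)$ only depends on $x$ and $a(F)$. Fix a general $x$, and write
$$y(\cdot,x)^*H'=\mu(A_1)+h_1\lambda+a^*\theta_1$$
on the corresponding open subset $W_x$ of $U_{c-1}$. The cube of this class is zero. By Lemma \ref{avoid}, $W_x$ contains a fiber $(\PP^{r-1})^3$ of the Uhlenbeck morphism, so $h_1=0$. Next let $\Gamma\not\ni x$ be a smooth curve in one of finitely many fixed very ample classes spanning $N^1(X)$. Let $\PP^3\subset\Gamma^{(l)}$ be a linear system, with $l$ fixed. For a general $F\in U_{c-1-l}$, the preimage of $\PP^3$ in $\Quot(F|_\Gamma,l)$ maps to $W_x$. By \eqref{sweep}, our class restricts there to $A_1\cdot\Gamma$ times the hyperplane class of $\PP^3$. So $A_1=0$. Therefore $y(\cdot,x)$ contracts all the curves of $W_x$ that lie in a fiber of $a$. Such curves connect general points of a general fiber, and the claim follows.

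We can thus write $y(F,x)=g(a(F)+\alb(x),x)$ for a rational map $g:J\times X\dashrightarrow X'$. Every point $(s,x)$ is the image of a point at which $W\to J\times X$ is smooth. Indeed, it suffices to modify a general bundle along a reduced divisor of degree $2g(\Gamma)$ on $\Gamma$, with a suitable image in $J$. So $g$ is a morphism. The same construction for $f^{-1}$ gives inverses to the maps $g_s=g(s,\cdot)$.

Finally, a sheaf $E\in\Sigma_l\cap\Omega$ is a modification at each $x_i$, so $f(E)$ is singular at the $l$ points $g_{a(E)}(x_i)$. Its Uhlenbeck fiber has dimension $l(r-1)$, which forces $f(E)\in\Sigma'_l$.
\end{proof}

\subsection{The polarization}

\begin{prop}\label{polar}
We have $A=g_s^*H'$, and this class is proportional to $H$.
\end{prop}

\begin{proof}
Let $\Gamma$ be as in the previous proof, and $l=2g(\Gamma)$. Consider the sheaves $E\in\Sigma_l\cap\Omega$ with $a(E)=s$ whose singular points lie on $\Gamma$. They form an irreducible variety, which dominates $U_{c-l}$ by taking double duals. By Proposition \ref{surface}, $f$ identifies it with the variety defined in the same way by $\varphi(s)$ and $g_s(\Gamma)$. So for a general such $E$, both $E^\dd$ and $f(E)^\dd$ are general.

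Keep $E^\dd$ fixed, and let the singular points move in a pencil on $\Gamma$. We get a curve $T\subset\Omega$ through $E$, of some degree $n$ over the pencil, on which $a$ is constant. Formula \eqref{sweep} on $X$ and Lemma \ref{dd} on $X'$ give
$$n\,A\cdot\Gamma=D'\cdot T\ge n\,H'\cdot g_s(\Gamma).$$
Keeping $f(E)^\dd$ fixed instead, we get a curve $T'$. Formula \eqref{sweep} on $X'$, and Lemma \ref{dd} on $X$ for the generators of $\cK$, give
$$n'H'\cdot g_s(\Gamma)=D'\cdot T'=\mu(A)\cdot T'\ge n'A\cdot\Gamma.$$
Hence $A=g_s^*H'$. This is an integral class of square $H'^2$ in $\cK$, so it is proportional to $H$.
\end{proof}

\subsection{The sheaves}

\begin{prop}\label{stratum}
There is a constant $l$ such that, for $c\gg0$ and for $E$ in a dense subset of $\Sigma_l$, we have $f(E)\simeq(g_{a(E)})_*E\otimes N$ for some line bundle $N$.
\end{prop}

\begin{proof}
Choose $l\ge3$ such that the sum maps $X^{l-1}\to J$ and $X^l\to J$ are surjective with connected fibers. Let $Y\subset X^l$ be a general fiber, $Y^\circ\subset Y$ the complement of the diagonals, and $F\in U_{c-l}$ a general bundle. On the modifications $E$ of $F$ over $Y^\circ$, the isomorphism $g=g_{a(E)}$ is constant.

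Let $T\subset\Omega$ be the closure of a curve of such modifications, and $Z$ the cycle it sweeps out. Then $D'\cdot T=A\cdot Z=H'\cdot g_*Z$. By the equality case of Lemma \ref{dd}, the bundle $F'=f(E)^\dd$ is the same for all these $E$. So $f$ induces an isomorphism
$$\prod_i\PP(F_{x_i})\longrightarrow\prod_i\PP(F'_{g(x_i)})$$
of bundles over $Y^\circ$. The way it permutes the factors is constant and commutes with $\fS_l$, hence is trivial.

The first factor gives a morphism from $Y^\circ$ to the scheme of fiberwise isomorphisms between $\PP(F)$ and $g^*\PP(F')$, which is affine over $X$. This morphism extends to $Y$, since the diagonals have codimension two. It is then constant on the fibers of the first projection $Y\to X$, which are complete and connected. We get an isomorphism $\PP(F)\simeq g^*\PP(F')$, which by symmetry induces $f$ on every factor. It lifts to an isomorphism $g_*F\otimes N\simeq F'$, sending $g_*E\otimes N$ to $f(E)$.
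\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We need one more ingredient, whose proof we give at the end of the section. For an irreducible representation $V$ of $\PGL_r$, of highest weight $\omega=(\omega_1\ge\dots\ge\omega_r)$ with $\sum\omega_i=0$, we let $|V|=\omega_1-\omega_r$. We denote by $V(F)$ the bundle associated with $V$ and a bundle $F$ of rank $r$.

\begin{lemma}\label{vanishing}
Fix a divisor $B$ on $X$. For $c\gg0$ and $F\in U_c$ very general, and for every nontrivial irreducible $V$, the bundle $V(F)\otimes\cO(|V|B)$ has no nonzero section on any finite \'etale cover of $X$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Corollary \ref{fibers} and Propositions \ref{surface} and \ref{polar}. The pairs $(s,N)$ such that $N^r\otimes g_{s*}L\simeq L'$ form a finite \'etale cover of $J$. On its pull-back $\widetilde U$ to $U$ we have two morphisms to $M'$, namely $f$ and
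$$f_0(E,N)=(g_{a(E)})_*E\otimes N.$$
The latter is defined on the components where the second Chern class is $c'$, since $g_s$ preserves slope-stability. The general fiber of $\Sigma_l\to J$ is irreducible, so $\Sigma_l$ has irreducible preimage in each component of $\widetilde U$. By Proposition \ref{stratum}, we can replace $\widetilde U$ by a component in which $f=f_0$ over $\Sigma_l$.

Let $\widetilde\Sigma$ be the preimage of $\Sigma_{l+1}$. By Section \ref{sec:modif}, the branches of the closure of $\Sigma_l$ span the tangent space of $U$ along $\Sigma_{l+1}$. So $f$ and $f_0$ agree to first order along $\widetilde\Sigma$. Suppose that $f\ne f_0$. The leading term of their difference is then a nonzero section of $S^j\cN^\vee\otimes T_M$ on $\widetilde\Sigma$, where $\cN$ is the normal bundle and $j\ge2$.

Fix a very general double dual $F$ and order the singular points. The bundle $T_M$ then has a filtration whose graded pieces are $\cO$, the pull-backs of $T_X$, the $T_i$ and the $\cN_i$. For one of these pieces $P$ we get a nonzero section of
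$$S^{j_1}\cN_1^\vee\otimes\dots\otimes S^{j_{l+1}}\cN_{l+1}^\vee\otimes P,\qquad \textstyle\sum j_i=j.$$
It extends across the diagonals to a finite \'etale cover of $\PP(F)^{l+1}$. Now $P$ involves at most one of the factors. If $j_i>0$ for a factor that $P$ does not involve, we restrict the section to that factor. Otherwise we restrict it to the factor of $P$.

Denote by $T$ the relative tangent bundle of $\PP(F)\to X$. By \eqref{normal}, we obtain on an \'etale cover of $\PP(F)$ a nonzero section of $S^kT\otimes K^k\otimes P_0$, where
$$k\ge1\text{ and }P_0=\cO,\qquad\text{or}\qquad k\ge2\text{ and }P_0\in\{T_X,\ T,\ T^\vee\otimes K^{-1}\}.$$
Let $V$ be an irreducible summand of the space of sections on a fiber $\PP^{r-1}$. Evaluating at a point shows that $\omega_1\ge k$ if $P_0=\cO$, and $\omega_1\ge k-1$ otherwise. So $V$ is nontrivial and $|V|\ge k$. Choose $B$ such that $\cO$, $K$ and $T_X\otimes K$ embed in sums of copies of $\cO(B)$. Pushing our section down to the cover of $X$, we contradict Lemma \ref{vanishing}.

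Thus $f=f_0$. The formula extends by continuity to all the slope-stable sheaves. If $\Aut^0(X)$ is linear, the family $g_s$ is constant since $J$ is complete. The cover is then trivial and $N$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vanishing}]
Sections of $V(F)\otimes\cO(|V|B)$ are sections of a line bundle on the bundle of complete flags of $F$. Taking a norm replaces $\omega$ by a multiple, so we can ignore the covers. There are countably many $V$. By semicontinuity it is enough to get a contradiction, for $c\gg0$ independently of $V$, when every locally free $F\in U_c$ has a nonzero section.

Let $\Phi$ be the flag bundle of $F_0$, and let $z_1,\dots,z_n\in\Phi$ be general points, with $n=c-c_0$. The point $z_i$ lies over some $x_i\in X$. We write it as $\langle e_r\rangle\subset\dots\subset\langle e_r,\dots,e_2\rangle$ in a local frame. Let $E\subset F_0$ be the modification defined by the hyperplanes of these flags. Near $x_i$, with local coordinates $u,v$, it is generated by $p=ue_1$, $q=ve_1$ and $e_2,\dots,e_r$, with the single relation $vp-uq=0$. By Section \ref{sec:modif}, there is a deformation $\cF$ of $E$ over $\CC[[t]]$ which is given at each $x_i$ by the relation
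$$vp-uq+te_r=0.$$
Its generic fiber is locally free, so it has a section. After multiplying by a power of $t$, this section specializes outside the $x_i$ to a nonzero section $\sigma$ of $V(F_0)\otimes\cO(|V|B)$.

We claim that $\sigma$, seen on $\Phi$, has multiplicity at least $|V|/2$ at each $z_i$. Formally near $x_i$ we have $\cF=\cR\oplus\cO^{r-2}$, where $\cR$ is generated by $p,q,e_r$. Give these three generators degree $1/2$, the other ones degree $0$, and $u,v,t$ degree $1$. Then $e_1$ has degree $-1/2$, and $\det\cR$ is generated in degree zero. Outside the origin, $\cR$ is the pull-back of $T_{\PP^2}(-1)$, and $V(\cF)$ is a sum of symmetric powers of $\cR$. The symmetric powers of $T_{\PP^2}(-1)$ have no sections after a negative twist. So the local sections of $V(\cF)$ only have terms of nonnegative degree.

Write $\sigma=\sum\sigma_\beta(u,v)e_\beta$ in a basis of weight vectors of $V$, of degrees $d_\beta\geq-|V|/2$. We have just seen that $\sigma_\beta$ vanishes to order at least $-d_\beta$. On the big cell centered at $z_i$, the section $e_\beta$ is a polynomial of weighted degree $d_\beta+|V|/2$, in coordinates of weights $0$, $1/2$ or $1$. It vanishes at least to that order, and the claim follows.

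Finally, fix a finite morphism $\Phi\to\PP^d$, with $d=\dim\Phi$. The divisor of $\sigma$ pushes forward to a hypersurface of degree at most $C|V|$, where $C$ does not depend on $V$. This hypersurface has multiplicity at least $|V|/2$ at $n$ general points. If $n\ge k^d$, we can specialize $k^d$ of these points to a grid, which shows that its degree is at least $k|V|/2$. For $k>2C$ this is a contradiction.
\end{proof}

\section{Automorphism groups}

\begin{proof}[Proof of Theorem \ref{aut}]
By Theorem \ref{main}, any automorphism is given on the slope-stable locus by $E\mapsto g_*E\otimes N$, where $g^*H\equiv H$ and $g_*L\otimes N^r\simeq L$. Conversely, every such pair $(g,N)$ acts on $M_c$. Indeed, in the coprime case all the sheaves are slope-stable, and in the other case $N$ is numerically trivial.

If the pair acts trivially, then $g$ fixes the singular point of each sheaf in $\Sigma_1$, so it is the identity. Then $N$ is one of the finitely many $r$-torsion line bundles, and $E\simeq E\otimes N$ for all $E\in U$. If $N$ were nontrivial these isomorphisms would be traceless, contradicting Theorem \ref{large}.
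\end{proof}

\noindent{\it Example}. Let $X$ be the square of an elliptic curve, $L=\cO_X$, and $\beta$ a nonzero endomorphism of $X=J$ with $\beta^2=0$. Translating a sheaf by $b$ adds $cb$ to $a(E)$. Therefore, translating each $E$ by $\beta(a(E))$ preserves $\beta\circ a$. This defines an automorphism of $M_c$, whose inverse is obtained from $-\beta$. Here $g_s$ is the translation by $\beta(s)$, and it does depend on $s$. This is a higher rank counterpart of the unnatural automorphisms of Hilbert schemes of abelian surfaces studied in \cite{girardet,bsv}.

\end{document}
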